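\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{mechanism}{Mechanism}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\textnormal{\textsc{OPT}}}
\newcommand{\rev}{\textnormal{\textsc{Rev}}}
\newcommand{\TPT}{\mathrm{TPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hPsi}{\widehat{\Psi}}

\begin{document}

\title{Computing Dominant-Strategy Mechanisms for Subadditive Bidders:\\ Pricing over a Fixed Core}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

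\begin{abstract}
We consider a revenue-maximizing seller with $m$ items and $n$ bidders whose valuations are \emph{subadditive over independent items}. For the special case of XOS valuations, Cai, Oikonomou and Zhao~\cite{COZ22} compute a constant-factor approximation to the optimal revenue in polynomial time, using a strengthened demand oracle. They left the subadditive case open.

We give a polynomial-time algorithm for subadditive bidders that uses ordinary value and demand queries. It outputs a deterministic, dominant-strategy, ex-post individually rational mechanism that earns a \emph{constant fraction} of the optimal Bayesian revenue. To our knowledge, even the existence of such a mechanism is new: the best ratio in dominant strategies was $O(\log\log m)$~\cite{DKL20}, and a constant was known only at Bayes--Nash equilibrium~\cite{CCW23}. The mechanism is either a rationed posted price mechanism or a sequential bundle pricing. With two-part tariffs in place of bundle prices, we compute a $170$-approximation for XOS bidders, without the strengthened oracle, and an $O(\log\log m)$-approximation for subadditive bidders. The algorithms also work from samples. They rest on a \emph{fixed core}, a bound on revenue by the welfare of truncated valuations in which the truncation does not depend on the mechanism.
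\end{abstract}

\section{Introduction}\label{sec:intro}

Revenue-optimal auctions for several items are hard to describe and hard to find, so a large literature looks for approximately optimal ones. Most of it concerns the \emph{item-independent} setting of Chawla, Hartline and Kleinberg~\cite{CHK07}. There are $n$ bidders and $m$ items, and the private information of bidder $i$ about item $j$ is an independent draw from a distribution $D_{ij}$ with support $\cT_{ij}$. The benchmark $\opt$ is the largest revenue of a Bayesian incentive compatible (BIC) and individually rational (IR) mechanism. A bidder has exponentially many types, while the distributions have only $T=\sum_{i,j}|\cT_{ij}|$ entries. An efficient algorithm should run in time polynomial in $T$.

Cai, Oikonomou and Zhao~\cite{COZ22} gave such an algorithm for XOS valuations. It returns a dominant strategy incentive compatible (DSIC) mechanism with revenue $\Omega(\opt)$. It needs an \emph{adjustable} demand oracle, which they prove cannot be simulated efficiently by the standard oracles. They asked for an extension to subadditive valuations, the class of all monotone valuations without complements. For that class two existence theorems are known. D\"utting, Kesselheim and Lucier~\cite{DKL20} obtain an $O(\log\log m)$-approximation in dominant strategies. Cai, Chen and Wu~\cite{CCW23} obtain a constant at a Bayes--Nash equilibrium of a simultaneous auction. Neither revenue theorem comes with an efficient algorithm. We obtain a constant ratio, dominant strategies and polynomial time together.

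\begin{quote}
\textbf{Result I:} For asymmetric subadditive bidders with independent items, a deterministic, DSIC and ex-post IR mechanism with revenue at least $\opt/1000$ can be computed in polynomial time with value and demand queries (Theorem~\ref{thm:main}).
\end{quote}

\paragraph{The Mechanisms.} We use three formats. Each visits the bidders once, in the order $1,\dots,n$. The first two are the formats of~\cite{CZ17,COZ22}.

\paragraph{Rationed Posted Prices (RPP).} Bidder $i$ may take one unsold item $j$, at a personal price $r_{ij}$.

\paragraph{Two-Part Tariffs (TPT).} Items have anonymous prices. A bidder who pays an entry fee, which may depend on her identity and on the unsold items, may buy any set of unsold items at these prices.

\paragraph{Sequential Bundle Pricing (SBP).} Each bidder faces a price for every set of unsold items and buys one set. The empty set is free. In our SBP, the price of a nonempty set is a fixed personal entry fee, plus anonymous item prices, plus a surcharge that estimates the fees which the sale would cost the seller later.

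\medskip
Result I outputs an RPP or an SBP. Our second result stays within the formats of~\cite{COZ22}.

\begin{quote}
\textbf{Result II:} With value and demand queries, one can compute in polynomial time an RPP or a TPT with revenue at least $\opt/170$ for XOS bidders, and $\Omega(\opt/\log\log m)$ for subadditive bidders (Theorem~\ref{thm:tpt}).
\end{quote}

So the adjustable demand oracle can be dispensed with, and the revenue theorem of~\cite{DKL20} becomes constructive. Both results extend to unknown distributions, a case that~\cite{COZ22} treat for constrained-additive valuations.

\begin{quote}
\textbf{Result III:} If single items have values in $[0,1]$, Results I and II hold with sample access alone, up to an additive loss $\varepsilon$, in time polynomial in $n$, $m$ and $1/\varepsilon$ (Theorem~\ref{thm:samples}).
\end{quote}

\begin{table}[ht]
\centering\small
\begin{tabular}{llllll}
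\hline
 & Valuations & Ratio & Format & Incentives & Polynomial time\\
\hline
\cite{COZ22} & XOS & $O(1)$ & RPP, TPT & DSIC & adjustable demand oracle\\
\cite{DKL20} & subadditive & $O(\log\log m)$ & RPP, TPT & DSIC & --\\
\cite{CCW23} & subadditive & $231$ & simultaneous & Bayes--Nash & --\\
\hline
Theorem~\ref{thm:main} & subadditive & $1000$ & RPP, SBP & DSIC & demand oracle\\
Theorem~\ref{thm:tpt} & XOS & $170$ & RPP, TPT & DSIC & demand oracle\\
Theorem~\ref{thm:tpt} & subadditive & $O(\log\log m)$ & RPP, TPT & DSIC & demand oracle\\
Theorem~\ref{thm:exist} & subadditive & $167$ & RPP, SBP & DSIC & --\\
\hline
\end{tabular}
\caption{Approximations to $\opt$ for asymmetric bidders. All the algorithms also use value queries.}
\end{table}

\paragraph{Scope of the Results.} Our SBP has a description of polynomial size, and the price of any bundle can be evaluated in polynomial time. Its prices are not additive, however. Finding an exactly optimal bundle is therefore not a demand query, and we do not claim that a bidder can do it efficiently. The revenue guarantee does not need her to. She can compute a \emph{suggested bundle} with $O(m)$ queries, and it is enough that she buys something whenever this bundle gives her positive utility. We do not know whether RPPs and TPTs alone achieve a constant for subadditive bidders; the analogous question about item prices for welfare is open~\cite{MNP26}. Finally, our mechanisms are tuned to an arrival order fixed in advance, whereas the prices of~\cite{COZ22} work for every order.

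\subsection{Our Approach and Techniques}

The benchmark of Cai and Zhao~\cite{CZ17} bounds the revenue of a mechanism by its welfare under truncated valuations, called the core, plus terms covered by an RPP. The truncation depends on the allocation rule of the mechanism, which makes the core a non-concave function of that rule. The lifted linear program of~\cite{COZ22} is built to optimize in spite of this dependence. We remove the dependence.

\paragraph{A Fixed Core.} We solve a small matching LP that involves single-item values only. An RPP earns a constant fraction of its value $R$. Its dual gives a base price $z_j$ for each item and a threshold $\lambda_i$ for each bidder, with $\sum_jz_j+\sum_i\lambda_i=R$. For bidder $i$, we discard each item $j$ worth more than $z_j+\lambda_i$ and deduct the base prices of the others. If $W$ is the optimal ex-ante welfare of the resulting valuations, then
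\[
\opt\le 2W+4R .
\]
What remains is to collect, as revenue, the welfare of one fixed instance. A demand query in that instance is an ordinary demand query in the original one.

\paragraph{From Welfare to Fixed Fees.} A bidder may contribute to $W$ through rare, very valuable bundles, and a fixed fee does not capture such a contribution. We use a price-adjustment process on \emph{trimmed} demand sets to give each bidder a target, independent of her type, and a request that is either empty or worth at least the target. The requests are feasible ex ante, and the targets that are met account for a constant fraction of $W$, up to $O(R)$. The scores of~\cite{CC23,MNP26} then resolve conflicts among the requests. This yields a plan that would collect large fees from obedient bidders.

\paragraph{Pricing a Plan.} A strategic bidder need not follow the plan, and the seller cannot efficiently predict what she will do. We therefore let her buy any bundle, provided that she pays her fee and reimburses the seller for the harm done to the rest of the plan. Every purchase is then at least as good for the seller as the plan, so we never have to compute a best response.

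\paragraph{Finding a Tariff without Solving for the Core.} For Result II we simulate the tariff and raise the prices of the items that sell too often. The inequalities behind the posted-price theorems of~\cite{FGL15,DKL20} can be arranged so that their error term is the regret of this process against an ideal price vector. The algorithm never needs to know that vector.

\subsection{Related Work}

\paragraph{Revenue Benchmarks.} The core--tail method originates with Li and Yao~\cite{LY13}. Rubinstein and Weinberg~\cite{RW15} extended it to one subadditive bidder, using concentration results of Talagrand and Schechtman~\cite{Tal95,Sch03}. Two-part tariffs for many bidders were analyzed in~\cite{CM16,CZ17}, and entry fees set from samples appear in~\cite{CD17,COZ22}. Our proof of the fixed-core bound borrows the treatment of favorite and non-favorite items from~\cite{CDW16,CZ17}. It also uses the price-discounting argument usually attributed to Nisan (see~\cite{CHK07,RW15}). The matching LP and its rounding follow Chawla, Hartline, Malec and Sivan~\cite{CHMS10}. The new step is to truncate according to the dual of that LP.

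\paragraph{Subadditive Prophet Inequalities.} Feige~\cite{Fei09} approximated subadditive welfare offline. Correa and Cristi~\cite{CC23} proved that a constant-competitive online algorithm exists. MacRury et al.~\cite{MNP26} made it efficient through recursive height scores, and Kroll et al.~\cite{KMRS26} improved the ratio to $4$. The conflict resolution in Appendix~\ref{app:plan} is the construction of~\cite{MNP26}, with the mirroring argument of~\cite{CC23}; we reprove it in the form we need. Pricing a bundle at the loss in continuation value is also known for welfare; see~\cite[Section~7]{CC23} and~\cite{BHK24}. These results concern welfare and give no revenue guarantee.

\paragraph{Learning Prices.} D\"utting et al.~\cite{DKLRS24} showed that prices at which every item sells with probability $1/2$ approximate XOS welfare, and that such prices can be learned from samples. See~\cite{RS26,CD26} for more recent work on combinatorial auctions with samples. Our XOS tariff aims at the same sale probability. Our price updates are Zinkevich's online gradient method~\cite{Zin03}.

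\section{Preliminaries}\label{sec:prelim}

Bidder $i$ has type $t_i=(t_{ij})_{j\in[m]}$. The coordinates $t_{ij}\sim D_{ij}$ are mutually independent and have finite supports $\cT_{ij}$, and $D_i$ is the law of $t_i$. For a vector $p$ and a set $X$ of items, $p(X)=\sum_{j\in X}p_j$. We write $\one$ for the all-ones vector, $\ind[\cdot]$ for an indicator, and $x^+=\max\{x,0\}$, coordinatewise for vectors.

\paragraph{Valuation Functions.} A function $u(t_i,S)$ is \emph{subadditive over independent items}~\cite{RW15} if $u(t_i,\emptyset)=0$, it is monotone and subadditive in $S$, and it depends on $t_i$ only through $(t_{ij})_{j\in S}$. Every valuation $v_i$ has this property. It is \emph{XOS} if moreover each $v_i(t_i,\cdot)$ is a maximum of nonnegative additive functions. This covers the XOS and constrained-additive valuations of~\cite{COZ22}. Let $V_{ij}=v_i(t_i,\{j\})$, which is a function of $t_{ij}$, and let $G_{ij}(r)=\Pr[V_{ij}\ge r]$.

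\paragraph{Mechanisms.} A mechanism is BIC if truthful reporting maximizes each bidder's expected utility when the others are truthful, and DSIC if it does so whatever the others report. It is interim IR if every type has nonnegative expected utility, and ex-post IR if a truthful bidder's utility is always nonnegative. $\opt$ is the supremum of the expected revenue $\rev(\cM)$ over randomized, BIC and interim IR mechanisms $\cM$.

For item prices $p$, the tariff $\TPT(p)$ sets its entry fees as in~\cite{COZ22}. When bidder $i$ finds the set $A$ unsold, the seller draws a fresh $t_i'\sim D_i$ and asks for the fee $\max_{X\subseteq A}\{v_i(t_i',X)-p(X)\}$. In an RPP, a TPT or an SBP, each bidder chooses from a menu that does not depend on her own type and that allows her to leave for free. All three are therefore DSIC and ex-post IR. A bidder who is indifferent between accepting an offer and leaving accepts it.

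\paragraph{Access to the Valuations.} A \emph{value query} $(i,t_i,S)$ returns $v_i(t_i,S)$. A \emph{demand query} $(i,t_i,p)$, with $p\ge0$, returns a maximizer of $v_i(t_i,X)-p(X)$ under a fixed tie-breaking rule. We restrict a demand query to a set $A$ by pricing each $j\notin A$ at $V_{ij}+1$; by subadditivity, no maximizer contains such an item. A bidder who enters a TPT receives the answer to her demand query on the unsold items. We let $b$ bound the bit complexity of the probabilities in the $D_{ij}$ and of the values $v_i(t_i,S)$. Each query counts as one step.

\section{Pricing over a Fixed Core}\label{sec:main}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Suppose that the valuations are subadditive over independent items, and let $\delta\in(0,1)$. There is an algorithm with value and demand queries that runs in time $\poly(n,m,T,b,\log(1/\delta))$ and, with probability at least $1-\delta$, outputs an RPP or an SBP with revenue at least $\opt/1000$.

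For the SBP, the price of any bundle, and a suggested bundle for any type, can be computed in polynomial time with the same queries. The revenue bound holds as long as each bidder buys some nonempty bundle whenever her suggested bundle has positive utility. In particular, it holds for utility-maximizing bidders.
\end{theorem}

For tariffs we prove the next theorem. Throughout, $\ell=\lceil\log_2\log_2(16m)\rceil$.

\begin{theorem}\label{thm:tpt}
With the same queries, running time and success probability, one can compute an RPP or a TPT with revenue at least $\opt/(170\,\ell)$. If the valuations are XOS, its revenue is at least $\opt/170$.
\end{theorem}

\subsection{Tour of the Algorithm}\label{sec:tour}

We describe four steps and state what each one guarantees. The proofs are in Appendix~\ref{app:main}.

\paragraph{Step 0: Solve a Matching LP.} The following LP has a variable $x_{ijr}\ge0$ for each bidder $i$, item $j$ and point $r$ in the support of $V_{ij}$. The variable stands for the probability of offering $j$ to $i$ at price $r$.
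\begin{equation}\label{eq:lp}
\begin{aligned}
\max\quad&\sum_{i,j,r}x_{ijr}\,r\,G_{ij}(r)\\
\text{s.t.}\quad&\sum_{i,r}x_{ijr}G_{ij}(r)\le1\ \ \forall j,\qquad
\sum_{j,r}x_{ijr}G_{ij}(r)\le1\ \ \forall i,\qquad
\sum_rx_{ijr}\le1\ \ \forall i,j.
\end{aligned}
\end{equation}

\begin{definition}\label{def:dual}
A \emph{dual solution} consists of nonnegative numbers $z_j,y_i,\rho_{ij}$ such that
\begin{equation}\label{eq:dual}
(r-z_j-y_i)\,G_{ij}(r)\le\rho_{ij}\qquad\text{for all $i,j$ and all real $r\ge0$.}
\end{equation}
Put $\lambda_i=y_i+\sum_j\rho_{ij}$. The \emph{value} of the solution is $R=\sum_jz_j+\sum_i\lambda_i$.
\end{definition}

\begin{lemma}\label{lem:rpp}
In deterministic polynomial time one can compute a dual solution, of some value $R$, and an RPP with revenue at least $4R/27$.
\end{lemma}

From now on we fix an arbitrary dual solution. If $R=0$ then all valuations vanish, so assume $R>0$. The remaining steps access the $D_i$ only by sampling. For them, ``polynomial'' means polynomial in $n$, $m$, $b$, $\log(1/\delta)$ and the bit complexity of the dual solution.

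\paragraph{Step 1: Truncate the Valuations Once.}

\begin{definition}[Fixed core]\label{def:core}
Let $L_i(t_i)=\{j:V_{ij}\le z_j+\lambda_i\}$. The \emph{core valuation} of bidder $i$, and her \emph{core utility} at prices $p\ge0$, are
\[
w_i(t_i,S)=\max_{X\subseteq S\cap L_i(t_i)}\{v_i(t_i,X)-z(X)\},\qquad
g_i^p(t_i,A)=\max_{X\subseteq A}\{w_i(t_i,X)-p(X)\}.
\]
For $x\in\mathbb{R}^m_{\ge0}$, let $f(x)$ be the maximum of $\sum_i\E[w_i(t_i,S_i)]$ over randomized rules $t_i\mapsto S_i$ with $\sum_i\Pr[j\in S_i]\le x_j$ for all $j$. Let $W=f(\one)$.
\end{definition}

The functions $w_i$ and $g_i^p$ are subadditive over independent items, are at most $\lambda_i$ on single items, and can be evaluated with two queries (Lemma~\ref{lem:basic}).

\begin{theorem}\label{thm:core}
For every dual solution, $\opt\le2W+4R$.
\end{theorem}

\paragraph{Step 2: Replace Welfare by Targets.}

\begin{definition}[Seeds and requests]\label{def:request}
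A \emph{seed} for bidder $i$ is a pair $\omega_i=(p,e_i)$ of prices $p\ge0$ and a \emph{target} $e_i\in[0,m\lambda_i]$. Her \emph{request} $S_i(\omega_i,t_i)$ is empty unless $0<e_i\le g_i^p(t_i,[m])$. In that case, let $X$ be the maximizer of $w_i(t_i,X)-p(X)$ given by Lemma~\ref{lem:basic}, listed in increasing order. The request is the shortest prefix of $X$ whose core value is at least $e_i$.
\end{definition}

The prefix exists because $w_i(t_i,X)\ge g_i^p(t_i,[m])$, and it is found with $O(m)$ queries. Trimming keeps the price of a request below $e_i+\lambda_i$. This lets the targets account for both the prices and the utilities in the dual bound on $W$.

\begin{lemma}\label{lem:requests}
There are distributions $\Omega_1,\dots,\Omega_n$ over seeds, samplable in polynomial time, with the following properties. If $\omega_i\sim\Omega_i$ and $t_i\sim D_i$ are independent and $S_i=S_i(\omega_i,t_i)$, then
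\begin{enumerate}
\item $\sum_i\Pr[j\in S_i]\le2/3$ for every item $j$;
\item $W\le6B+7R$, where $B=\sum_i\E\big[e_i\,\ind[S_i\ne\emptyset]\big]$.
\end{enumerate}
\end{lemma}

\paragraph{Step 3: Choose a Plan for Obedient Bidders.}

\begin{definition}[Plan]\label{def:plan}
A \emph{plan} gives each bidder $i$ a seed $\omega_i$ and a set $O_i\subseteq[m]$. Her \emph{fee} is $\phi_i=e_i/12$ and her \emph{claim} is $Q_i(t_i)=S_i(\omega_i,t_i)\cap O_i$. For a type profile $t$ and a set $A$ of items, let $\psi_{n+1}(A;t)=0$ and
\begin{equation}\label{eq:psi}
\psi_i(A;t)=\phi_i\,\ind\big[w_i(t_i,A\cap Q_i(t_i))\ge2\phi_i\big]+\psi_{i+1}\big(A\setminus Q_i(t_i);t\big).
\end{equation}
Let $\Psi_i(A)=\E_t[\psi_i(A;t)]$.
\end{definition}

In words, each bidder takes what is left of her claim, and pays her fee if this set is worth at least twice the fee. By backward induction, $\psi_i(A;t)$ is monotone in $A$ and depends only on $t_i,\dots,t_n$. It lies in $[0,mR]$. Put $\zeta=R/(4000n)$.

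\begin{lemma}\label{lem:plan}
In polynomial time one can compute a list of plans such that, with probability at least $1-\delta/2$, some plan on the list has $\Psi_1([m])\ge B/72-\zeta$.
\end{lemma}

\subsection{Our Mechanism and the Proof of Theorem~\ref{thm:main}}\label{sec:mechanism}

\begin{mechanism}[Sequential bundle pricing from a plan]\label{mech:sbp}
The mechanism is described by the dual solution, a plan, and stored type profiles $t^{(1)},\dots,t^{(N)}$. Define
\[
\hPsi_i(A)=\frac1N\sum_{k=1}^N\psi_i(A;t^{(k)}),\qquad
\Delta_i(A,X)=\hPsi_{i+1}(A)-\hPsi_{i+1}(A\setminus X).
\]
When bidder $i$ finds the set $A$ unsold, she may leave for free or buy any nonempty $X\subseteq A$ at the price
\[
\phi_i+z(X)+\Delta_i(A,X).
\]
Her \emph{suggested bundle} is a maximizer of $v_i(t_i,X)-z(X)$ over $X\subseteq A\cap Q_i(t_i)\cap L_i(t_i)$.
\end{mechanism}

Since $\hPsi_{i+1}$ is monotone, $\Delta_i(A,X)$ is nonnegative and monotone in $X$. One price takes $O(Nnm)$ queries, all on stored types. A bidder's choice may depend on her own type, on the past and on private coins.

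\begin{lemma}\label{lem:pricing}
Suppose that $|\hPsi_i(A)-\Psi_i(A)|\le\zeta$ for all $i$ and $A$, and that each bidder buys a nonempty bundle whenever her suggested bundle has positive utility. Then Mechanism~\ref{mech:sbp} has revenue at least $\hPsi_1([m])-2n\zeta$.
\end{lemma}

\begin{proof}
Let $A_i$ be the unsold set when bidder $i$ arrives, $X_i$ her purchase and $P_i$ her payment. Condition on $A_i=A$, an event independent of $t_i$. Write $Q=Q_i(t_i)$ and $I=\ind[w_i(t_i,A\cap Q)\ge2\phi_i]$. We claim that
\begin{equation}\label{eq:buy}
\phi_i\,\ind[X_i\neq\emptyset]\ \ge\ \phi_iI-\Delta_i(A,Q).
\end{equation}
The right side is positive only if $I=1$ and $\Delta_i(A,Q)<\phi_i$. In that case the suggested bundle $X\subseteq Q$ has $v_i(t_i,X)-z(X)=w_i(t_i,A\cap Q)\ge2\phi_i>0$. So it is nonempty, and its utility is at least $\phi_i-\Delta_i(A,Q)>0$. The bidder then buys something, and the left side equals $\phi_i$. This proves~\eqref{eq:buy}.

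Whatever she chooses, $P_i\ge\phi_i\ind[X_i\ne\emptyset]+\Delta_i(A,X_i)$. Together with~\eqref{eq:buy}, this gives
\[
P_i+\hPsi_{i+1}(A_{i+1})\ \ge\ \phi_iI+\hPsi_{i+1}(A\setminus Q)\ \ge\ \phi_iI+\Psi_{i+1}(A\setminus Q)-\zeta .
\]
By~\eqref{eq:psi} and the independence of the bidders, the right side has expectation $\Psi_i(A)-\zeta\ge\hPsi_i(A)-2\zeta$. Hence $\E[P_i]\ge\E[\hPsi_i(A_i)]-\E[\hPsi_{i+1}(A_{i+1})]-2\zeta$. Summing over $i$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:sbp}
Given a dual solution, one can compute in polynomial time an SBP $\cM$ and a number $C$ such that, with probability at least $1-\delta$,
\[
\rev(\cM)\ge C\qquad\text{and}\qquad\opt\le864\,C+19R .
\]
The first inequality needs only the assumption on the bidders in Lemma~\ref{lem:pricing}.
\end{proposition}

\begin{proof}
Compute the list of Lemma~\ref{lem:plan}, and let $M$ be its length. Draw
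$N=\lceil(mR/\zeta)^2\ln(4Mn2^m/\delta)\rceil$
fresh type profiles. This number is polynomial, since $mR/\zeta=4000nm$. By Hoeffding's inequality and a union bound, with probability at least $1-\delta/2$ we have $|\hPsi_i(A)-\Psi_i(A)|\le\zeta$ for every plan on the list, every $i$ and every $A$. Assume that this event and the event of Lemma~\ref{lem:plan} both occur.

Let $\cM$ be Mechanism~\ref{mech:sbp} for the plan with the largest $\hPsi_1([m])$, and let $C=\hPsi_1([m])-2n\zeta$. Lemma~\ref{lem:pricing} gives $\rev(\cM)\ge C$. Moreover,
$C\ge B/72-(2n+2)\zeta\ge B/72-R/1000$.
By Theorem~\ref{thm:core} and Lemma~\ref{lem:requests}, $\opt\le12B+18R\le864\,C+19R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:rpp} and then Proposition~\ref{prop:sbp}. Output the RPP if $4R/27\ge C$, and the SBP otherwise. With probability at least $1-\delta$, the revenue is at least $C^*=\max\{C,4R/27\}$, and
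\[
\opt\le\Big(864+19\cdot\frac{27}{4}\Big)C^*\le1000\,C^*.\qedhere
\]
\end{proof}

\subsection{Two-Part Tariffs and the Proof of Theorem~\ref{thm:tpt}}\label{sec:tpt}

For tariffs we skip Steps 2 and 3 and search directly among the mechanisms $\TPT(z+p)$. The search is described and analyzed in Appendix~\ref{app:tpt}, which proves the following.

\begin{proposition}\label{prop:tpt}
Let $\kappa=1$ if the valuations are XOS, and $\kappa=\ell$ otherwise. Given a dual solution, one can compute in polynomial time prices $p\ge0$ and a number $C$ such that, with probability at least $1-\delta$,
\[
\rev(\TPT(z+p))\ge C\qquad\text{and}\qquad\opt\le\kappa\,(16\,C+22.5R).
\]
The algorithm does not need to know whether the valuations are XOS.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:tpt}]
Apply Lemma~\ref{lem:rpp} and Proposition~\ref{prop:tpt}. Output the RPP if $4R/27\ge C$, and the tariff otherwise. With probability at least $1-\delta$, the revenue is at least $C^*=\max\{C,4R/27\}$, and $\opt\le\kappa(16+22.5\cdot27/4)C^*\le170\,\kappa\,C^*$.
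\end{proof}

\section{Sample Access to the Distributions}\label{sec:samples}

Only Step 0 reads the distributions explicitly. It can be run on empirical distributions, because a dual solution for those becomes a dual solution for the true ones after a small increase of each $\rho_{ij}$. Appendix~\ref{app:samples} gives the proof.

\begin{theorem}\label{thm:samples}
Suppose that $V_{ij}\in[0,1]$ for all $i,j$, and that we have samples from the $D_{ij}$ together with value and demand queries. For $\varepsilon,\delta\in(0,1)$, the conclusions of Theorems~\ref{thm:main} and~\ref{thm:tpt} hold with each revenue bound reduced by $\varepsilon$. The running time and the number of samples are $\poly(n,m,b,1/\varepsilon,\log(1/\delta))$.
\end{theorem}

\appendix

\section{Additional Preliminaries}\label{app:prelim}

Besides LP duality and standard sampling bounds, the algorithms rely on two classical facts.

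\begin{fact}[\cite{Mye81,RZ83}]\label{fact:myerson}
A buyer with random value $Y\ge0$ for one item picks a utility-maximizing pair (probability of receiving the item, payment) from a finite menu that contains $(0,0)$. Then her expected payment is at most $\sup_{s>0}s\Pr[Y\ge s]$.
\end{fact}

For types $t,t^1,t^2$ of one bidder, let $d(t;t^1,t^2)=|\{j:t_j\notin\{t^1_j,t^2_j\}\}|$.

\begin{fact}[{\cite[Theorem~3.1.1]{Tal95}}, control by two points]\label{fact:talagrand}
If $t$ has independent coordinates and $\mathcal{A}$ is a set of types of positive probability, then
\[
\E\Big[2^{\min_{t^1,t^2\in\mathcal{A}}d(t;t^1,t^2)}\Big]\le\Pr[\mathcal{A}]^{-2}.
\]
\end{fact}

We use it in the following form. Suppose that functions $g,h$ and a number $\lambda\ge0$ satisfy
\begin{equation}\label{eq:twopoint}
g(t)\le h(t^1)+h(t^2)+\lambda\,d(t;t^1,t^2)\qquad\text{for all }t,t^1,t^2 .
\end{equation}
Taking $\mathcal{A}=\{h\le\theta\}$ and applying Jensen's inequality, we get
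\begin{equation}\label{eq:conc}
\Pr[h\le\theta]\ge\alpha>0\quad\Longrightarrow\quad\E[g]\le2\theta+2\lambda\log_2(1/\alpha).
\end{equation}

\subsection{Basic Properties of the Core}

\begin{lemma}\label{lem:basic}
Let $p\ge0$.
\begin{enumerate}
\item $g_i^p(t_i,A)=\max_{X\subseteq A\cap L_i(t_i)}\{v_i(t_i,X)-z(X)-p(X)\}$, and every maximizer here also maximizes $w_i(t_i,X)-p(X)$ over $X\subseteq A$. Given the single-item values, one demand query finds a maximizer and one value query then gives $g_i^p(t_i,A)$.
\item $g_i^p$ is subadditive over independent items, and $g_i^p(t_i,A)\le\lambda_i|A|$. The same holds for $w_i=g_i^0$.
\item If $v_i$ is XOS, so is $w_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $i$ and $t_i$. (1) If $X'\subseteq X\cap L$ attains $w(X)$, then $w(X)-p(X)\le v(X')-z(X')-p(X')$. Conversely, $w(X)-p(X)\ge v(X)-z(X)-p(X)$ for every $X\subseteq A\cap L$. These two inequalities give both assertions.

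(2) Use the formula in (1). It shows that $g^0=w$, that $g^p(\emptyset)=0$ and that $g^p$ is monotone. For subadditivity, split a maximizer for $A\cup A'$ into disjoint parts inside $A$ and inside $A'$, and use the subadditivity of $v$. Whether $j\in L$ depends only on coordinate $j$, so $g^p(A)$ depends only on the coordinates in $A$. Finally, $g^p(\{j\})\le\lambda$ by the definition of $L$.

(3) If $v(S)=\max_k\sum_{j\in S}a^k_j$, then $w(S)=\max_k\sum_{j\in S\cap L}(a^k_j-z_j)^+$.
\end{proof}

The program that defines $f(x)$ is a finite LP. Dualizing its supply constraints gives
\begin{equation}\label{eq:fdual}
f(x)=\min_{p\ge0}\Big\{p\cdot x+\sum_i\E\big[g_i^p(t_i,[m])\big]\Big\}.
\end{equation}
The minimum is attained in $[0,R]^m$. Indeed, an item priced at $R\ge\lambda_i$ or more never adds core utility, so lowering a larger price to $R$ leaves every $g_i^p$ unchanged.

\begin{lemma}\label{lem:fee}
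Fix $i$, $p\ge0$ and $A$, and let $g=g_i^p(\cdot,A)$. Let $u\ge g$ be any function of the type, and let $t,t'\sim D_i$ be independent. Then
\[
\E[g(t)]\le4\,\E\big[u(t')\,\ind[u(t)\ge u(t')]\big]+4.5\lambda_i .
\]
\end{lemma}

\begin{proof}
Given $t,t^1,t^2$, split $A$ into the items where $t$ agrees with $t^1$, the other items where it agrees with $t^2$, and the rest. Lemma~\ref{lem:basic}(2) then gives~\eqref{eq:twopoint} with $h=g$ and $\lambda=\lambda_i$. For $\alpha\in(0,1]$, let $\theta(\alpha)$ be the least $\theta$ with $\Pr[g\le\theta]\ge\alpha$. By~\eqref{eq:conc},
\[
\E[g]\le2\theta(\alpha)+2\lambda_i\log_2(1/\alpha).
\]
Let $\alpha$ be the minimum of two independent uniform variables on $(0,1]$. Then $\theta(\alpha)$ has the law of $\min\{g(t),g(t')\}$, and $\E[\ln(1/\alpha)]=\int_0^12(1-\alpha)\ln(1/\alpha)\,d\alpha=3/2$. Hence
\[
\E[g]\le2\,\E[\min\{g(t),g(t')\}]+\frac{3\lambda_i}{\ln2}\le2\,\E[\min\{u(t),u(t')\}]+4.5\lambda_i .
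\]
By symmetry and $u\ge0$, we have $\E[\min\{u(t),u(t')\}]\le2\,\E[u(t')\ind[u(t)\ge u(t')]]$.
\end{proof}

\subsection{Price Adjustment}

Let $\eta=R/(100mn^2)$ and $K=(100mn)^2$, so that $\eta K=100mR$. \emph{Price adjustment with supply $q\in[0,1]$} starts at $p^1=0$. In round $k=1,\dots,K$ it receives a vector $d^k\in[0,n]^m$, which may depend on the past, and sets
\[
p^{k+1}=\big(p^k+\eta(d^k-q\one)\big)^+ .
\]
No price ever exceeds $100mnR$. Part~1 of the next lemma is the regret bound of~\cite{Zin03}.

\begin{lemma}\label{lem:adjust}
For every sequence $d^1,\dots,d^K$, the following hold.
\begin{enumerate}
\item $\frac1K\sum_k(d^k-q\one)\cdot(p^*-p^k)\le R/100$ for every $p^*\in[0,R]^m$.
\item If $d^k_j=0$ whenever $p_j^k>R$, then $\frac1K\sum_kd_j^k\le q+1/50$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking positive parts does not increase the distance to $p^*$, so
\[
\|p^{k+1}-p^*\|_2^2\le\|p^k-p^*\|_2^2-2\eta(d^k-q\one)\cdot(p^*-p^k)+\eta^2mn^2 .
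\]
Summing over $k$ bounds the average in (1) by $mR^2/(2\eta K)+\eta mn^2/2=R/100$. Under the hypothesis of (2), the price of $j$ never exceeds $R+\eta n\le2R$. Thus $\eta\sum_k(d_j^k-q)\le p_j^{K+1}\le2R$, and we divide by $\eta K$.
\end{proof}

\section{Missing Proofs from Section~\ref{sec:tour}}\label{app:main}

\subsection{Proof of Lemma~\ref{lem:rpp}}\label{app:rpp}

Solve~\eqref{eq:lp} and its dual, and let $R$ be their common value. The dual constraints are~\eqref{eq:dual} for $r$ in the support of $V_{ij}$. They imply~\eqref{eq:dual} for every $r\ge0$: either $G_{ij}(r)=0$, or rounding $r$ up to the next support point preserves $G_{ij}(r)$.

For prices $\mathbf{r}=(r_{ij})$ in $[0,\infty]$, with the convention $\infty\cdot0=0$, define
\begin{equation}\label{eq:F}
F(\mathbf{r})=\sum_{i,j}r_{ij}G_{ij}(r_{ij})\prod_{k\ne i}\big(1-G_{kj}(r_{kj})\big)\prod_{l\ne j}\big(1-G_{il}(r_{il})\big).
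\end{equation}
Bidder $i$ buys item $j$ if she can afford it, she can afford no other item, and no other bidder can afford it. These events are independent, so the RPP with prices $\mathbf{r}$ earns at least $F(\mathbf{r})$.

Choose the prices independently, with $r_{ij}=r$ with probability $x_{ijr}/3$ and $r_{ij}=\infty$ otherwise. By the constraints of~\eqref{eq:lp}, each of the two products in~\eqref{eq:F} has expectation at least $2/3$. Therefore $\E[F(\mathbf{r})]\ge(R/3)(2/3)^2=4R/27$. Each term of $F$ is a product of independent factors, so its conditional expectations can be computed exactly. Fixing the prices one at a time, without decreasing the conditional expectation, gives $F(\mathbf{r})\ge4R/27$. \qed

\subsection{Proof of Theorem~\ref{thm:core}}

Fix a BIC and interim IR mechanism and a bidder $i$. We drop the index $i$ and put $\rho=\sum_j\rho_j$, so that $\lambda=y+\rho$. Let $S(t)$ be the random set that she receives when she reports $t$, let $P(t)$ be her expected payment, and let $x_j(t)=\Pr[j\in S(t)]$. Put $U_j=V_j-z_j-y$. By~\eqref{eq:dual},
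\begin{equation}\label{eq:tail}
s\Pr[U_j\ge s]\le\rho_j\qquad\text{for all }s>0 .
\end{equation}
Let $J=J(t)$ be the smallest index that maximizes $U_j$. Define
\[
a(t)=\E\big[v(t,S(t)\setminus\{J\})\mid t\big],\qquad\pi(t)=P(t)-(z_J+y)\,x_J(t).
\]

\paragraph{The Favorite Item.} We first show that
\begin{equation}\label{eq:favorite}
\E[\pi(t)]\le2\,\E[a(t)]+2\rho .
\end{equation}
Fix $j$, and let $t,t'$ be types with $J(t)=J(t')=j$. By subadditivity, the utility of $t$ under truthful reporting is at most $x_j(t)V_j(t)+a(t)-P(t)$. By monotonicity, her utility from reporting $t'$ is at least $x_j(t')V_j(t)-P(t')$. So BIC and IR give
\begin{equation}\label{eq:approxic}
x_j(t)U_j(t)-\pi(t)+a(t)\ \ge\ \max\{0,\ x_j(t')U_j(t)-\pi(t')\}.
\end{equation}
Consider the single-item menu that consists of $(0,0)$ and the pairs $(x_j(t'),\pi(t')/2)$ for all $t'$ with $J(t')=j$ and $\pi(t')>0$. For every type $t$, let $(\bar x_j(t),c_j(t))$ be the pair picked by a buyer of value $U_j(t)^+$, under a fixed tie-breaking rule. Then $c_j\ge0$, and $\E[c_j]\le\rho_j$ by Fact~\ref{fact:myerson} and~\eqref{eq:tail}.

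We claim that $\pi(t)\le2a(t)+2c_j(t)$ whenever $J(t)=j$. This is clear if $\pi(t)\le0$. If $U_j(t)\le0$, then~\eqref{eq:approxic} gives $\pi(t)\le a(t)$. In the remaining case the pair of $t$ itself is on the menu, so
\[
\bar x_j(t)U_j(t)-c_j(t)\ge x_j(t)U_j(t)-\pi(t)/2 .
\]
Applying~\eqref{eq:approxic} to the pair that was picked gives
\[
x_j(t)U_j(t)-\pi(t)+a(t)\ge\bar x_j(t)U_j(t)-2c_j(t).
\]
The sum of these two inequalities is $c_j(t)+a(t)\ge\pi(t)/2$, which is the claim. Hence $\pi(t)\le2a(t)+2\sum_jc_j(t)$ for every $t$, and~\eqref{eq:favorite} follows.

\paragraph{The Other Items.} An item $j$ lies outside $L(t)$ exactly when $U_j>\rho$. For every set $S$, subadditivity and Definition~\ref{def:core} give
\begin{equation}\label{eq:others}
v(t,S\setminus\{J\})\le w(t,S)+z(S\setminus\{J\})+\sum_{j\ne J:\ U_j>\rho}(y+U_j).
\end{equation}
We have $\sum_j\Pr[U_j>\rho]\le1$. For $\rho>0$ this is~\eqref{eq:tail} at $s=\rho$, and for $\rho=0$ inequality~\eqref{eq:tail} forces every $U_j\le0$. Next, condition on $U_j=s>\rho$. The event $J\ne j$ requires $U_l\ge s$ for some $l\ne j$. By independence and~\eqref{eq:tail}, this has probability at most $\rho/s$. So the last sum in~\eqref{eq:others} has expectation at most $\sum_j\Pr[U_j>\rho](y+\rho)\le y+\rho$. Writing $S=S(t)$, we obtain
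\[
\E[a(t)]\le\E[w(t,S)]+\E[z(S\setminus\{J\})]+y+\rho .
\]

\paragraph{Summing over Bidders.} Since $P(t)\le\pi(t)+z_Jx_J(t)+y$, the last bound and~\eqref{eq:favorite} give
\[
\E[P(t)]\le2\,\E[w(t,S)]+2\,\E[z(S)]+3y+4\rho .
\]
The mechanism allocates each item at most once, so its interim rules are feasible for $f(\one)$. Summing over the bidders bounds its revenue by $2W+2z([m])+4\sum_i\lambda_i\le2W+4R$. \qed

\subsection{Proof of Lemma~\ref{lem:requests}}

We first bound the price of a request. Let $X$ maximize $w_i(t_i,X)-p(X)$, and let $Z\subseteq X$. Comparing $X$ with $X\setminus Z$ gives
\[
p(Z)\le w_i(t_i,X)-w_i(t_i,X\setminus Z)\le w_i(t_i,Z).
\]
A nonempty request $S$ is such a subset, and removing its last item brings its core value below $e_i$. Therefore every request satisfies
\begin{equation}\label{eq:trim}
p(S)\le e_i\,\ind[S\ne\emptyset]+\lambda_i,\qquad\text{and}\qquad p_j\le\lambda_i\le R\ \text{ for all }j\in S .
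\end{equation}

Run price adjustment with supply $1/2$. In round $k$, draw fresh independent types $t_i^k,\tilde t_i^k\sim D_i$ for every bidder, and set
\[
e_i^k=g_i^{p^k}(\tilde t_i^k,[m]),\qquad S_i^k=S_i\big((p^k,e_i^k),t_i^k\big),\qquad d_j^k=|\{i:j\in S_i^k\}|.
\]
By Lemma~\ref{lem:basic}, $(p^k,e_i^k)$ is a seed. Now let $k$ be uniform in $[K]$ and independent of the run, and define $\Omega_i$ as the law of $(p^k,e_i^k)$. The randomness of the run is part of this law, so each sample from $\Omega_i$ uses a new run. A run takes polynomial time, because all prices are multiples of $\eta/2$ and at most $\eta nK$. Since $t_i^k$ is independent of $(p^k,e_i^k)$, the pair $((p^k,e_i^k),t_i^k)$ has law $\Omega_i\times D_i$. Both properties in the lemma are sums of single-bidder expectations, so we may verify them on one common run.

By~\eqref{eq:trim}, Lemma~\ref{lem:adjust}(2) applies to every run. So $\sum_i\Pr[j\in S_i^k]\le1/2+1/50\le2/3$, which is the first property.

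Lemma~\ref{lem:adjust}(1) with $p^*=0$, followed by~\eqref{eq:trim}, gives
\[
\tfrac12\,\E[p^k([m])]\le\sum_i\E[p^k(S_i^k)]+R/100\le B+1.01R .
\]
Also, $e_i^k\ind[S_i^k\ne\emptyset]=e_i^k\,\ind[g_i^{p^k}(t_i^k,[m])\ge e_i^k]$. So Lemma~\ref{lem:fee}, applied with $u=g$ after conditioning on $p^k$, gives
\[
\sum_i\E\big[g_i^{p^k}(t_i^k,[m])\big]\le4B+4.5R .
\]
By~\eqref{eq:fdual}, every realization of $p^k$ gives an upper bound on $W$. Averaging these bounds yields
$W\le(2B+2.02R)+(4B+4.5R)\le6B+7R$. \qed

\subsection{Proof of Lemma~\ref{lem:plan}}\label{app:plan}

We use the height scores of~\cite{MNP26}. Let $\nu_i$ be the law of the request $S_i$ in Lemma~\ref{lem:requests}.

\paragraph{Heights.} Take the infinite rooted tree in which every node has $n$ children. Label the edge from each node to its $k$-th child with an independent set drawn from $\nu_k$. A node is \emph{live for $j$} if every label on its path from the root contains $j$. Let $H_j$ be the largest depth of a node that is live for $j$.

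By Lemma~\ref{lem:requests}(1), the expected number of nodes at depth $d$ that are live for $j$ is at most $(2/3)^d$. So the expected number of nodes that are live for some item is at most $3m$. In particular, the vector $H$ is finite almost surely. It is sampled by visiting the live nodes and drawing $n$ labels at each. Splitting the tree at its root shows the following. If $S_k\sim\nu_k$ and $H^k\sim H$, for $k\in[n]$, are all independent, then the vector with coordinates
\begin{equation}\label{eq:height}
\max\big(\{0\}\cup\{1+H_j^k:\ k\in[n],\ j\in S_k\}\big)
\end{equation}
has the law of $H$.

\paragraph{A Random Plan.} Independently draw $\omega_i\sim\Omega_i$ for every $i$, and copies $H^0,H^1,\dots,H^n$ of $H$. Put $O_i=\{j:H_j^i\ge H_j^0\}$. We show that this plan satisfies
\begin{equation}\label{eq:meanplan}
\E[\Psi_1([m])]\ge B/72 .
\end{equation}
Draw an independent type profile $t$, and write $S_k=S_k(\omega_k,t_k)$ and $Q_k=S_k\cap O_k$. In the recursion~\eqref{eq:psi} started at $[m]$, bidder $i$ takes the set $X_i=Q_i\setminus\bigcup_{k<i}Q_k$.

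Fix $i$ and condition on $(\omega_i,t_i)$. Define $H'$ by~\eqref{eq:height}, using the actual pairs $(S_k,H^k)$ for $k<i$ and fresh independent pairs for $k\ge i$. Then $H^i,H^0,H'$ are independent copies of $H$. If $H^0_j\ge H'_j$, then every $k<i$ with $j\in S_k$ has $H^k_j<H'_j\le H_j^0$, and so $j\notin Q_k$. Consequently,
\[
X_i\supseteq\{j\in S_i:\ H^i_j\ge H^0_j\ge H'_j\}.
\]
Permuting the three vectors on the right gives six identically distributed sets whose union is $S_i$. By subadditivity, at least one of them has core value at least $w_i(t_i,S_i)/6$. So each of them has this property with probability at least $1/6$. If $S_i\ne\emptyset$, then $w_i(t_i,S_i)/6\ge e_i/6=2\phi_i$. Bidder $i$ thus contributes at least $\E[\phi_i\ind[S_i\ne\emptyset]]/6$ to $\E[\Psi_1([m])]$. Since $\phi_i=e_i/12$, summing over $i$ proves~\eqref{eq:meanplan}.

\paragraph{Amplification.} Call a plan \emph{good} if $\Psi_1([m])\ge B/72-\zeta$, and let $\beta=\zeta/(mR)=1/(4000nm)$. The random plan is good with probability at least $\beta$. This is trivial if $B/72\le\zeta$. Otherwise it follows from
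\[
B/72\le\E[\Psi_1([m])]\le(B/72-\zeta)+mR\cdot\Pr[\text{good}].
\]
Abandon a draw once its $n+1$ trees have more than $6m(n+1)/\beta$ live nodes in total, and replace it by a plan with zero targets. By Markov's inequality this happens with probability at most $\beta/2$. Each draw now takes polynomial time and is good with probability at least $\beta/2$. A list of $\lceil(2/\beta)\ln(2/\delta)\rceil$ independent draws proves the lemma. \qed

\section{Computing a Two-Part Tariff}\label{app:tpt}

For $p\ge0$, consider a run of $\TPT(z+p)$, in which the bidders act on their true valuations $v_i$. Let $A_i$ be the unsold set when bidder $i$ arrives, and let $s_j(p)$ be the probability that item $j$ is eventually sold. The set $A_i$ is independent of $t_i$ and of the sample $t_i'$ that sets her fee, and $\Pr[j\notin A_i]\le s_j(p)$. Define
\[
\Phi(p)=p\cdot s(p)+\sum_i\E\big[g_i^p(t_i,A_i)\big].
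\]

\subsection{Analyzing the Revenue at Arbitrary Prices}

\begin{lemma}\label{lem:phirev}
For every $p\ge0$, $\rev(\TPT(z+p))\ge(\Phi(p)-4.5R)/4$.
\end{lemma}

\begin{proof}
Condition on $A_i=A$, and let $u(t_i)=\max_{X\subseteq A}\{v_i(t_i,X)-z(X)-p(X)\}$. The entry fee that bidder $i$ pays is $u(t_i')\ind[u(t_i)\ge u(t_i')]$. By Lemma~\ref{lem:basic}(1), $u\ge g_i^p(\cdot,A)$. So Lemma~\ref{lem:fee} bounds the expected fee from below by $(\E[g_i^p(t_i,A)]-4.5\lambda_i)/4$. The item prices bring in at least $p\cdot s(p)$ in addition.
\end{proof}

The next lemma adapts the arguments of~\cite{FGL15,DKLRS24} in Part~1, and of~\cite{DKL20} in Part~2. What matters for us is that $p^*$ does not depend on $p$.

\begin{lemma}\label{lem:smooth}\leavevmode
\begin{enumerate}
\item If the valuations are XOS, there is $p^*\in[0,R]^m$ such that, for all $p\ge0$,
\[
\Phi(p)\ge W/2-2\big(s(p)-\tfrac12\one\big)\cdot(p^*-p).
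\]
\item For subadditive valuations and any $q\in(0,1]$, there is $p^*\in[0,R]^m$ such that, for all $p\ge0$,
\[
\Phi(p)\ge f(q\one)-f(q^2\one)-\big(s(p)-q\one\big)\cdot(p^*-p).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=s(p)$. In both parts, the rules $t_i\mapsto S_i$ use coins independent of the mechanism, so $(t_i,S_i)$ is independent of $A_i$.

(1) Let the rules $S_i$ attain $W$. Since $w_i$ is XOS, there are numbers $a_{ij}\ge0$, determined by $(t_i,S_i)$ and zero outside $S_i$, such that $\sum_{j\in X}a_{ij}\le w_i(t_i,X)$ for all $X$, with equality at $X=S_i$. Put $W_j=\sum_i\E[a_{ij}]$. Then $\sum_jW_j=W$. Also $W_j\le R$, because $a_{ij}\le R\,\ind[j\in S_i]$. We have $g_i^p(t_i,A_i)\ge\sum_{j\in S_i\cap A_i}(a_{ij}-p_j)^+$, and therefore
\[
\sum_i\E[g_i^p(t_i,A_i)]\ge\sum_j(1-s_j)\sum_i\E\big[\ind[j\in S_i](a_{ij}-p_j)^+\big]\ge\sum_j(1-s_j)(W_j-p_j).
\]
Now take $p_j^*=W_j/2$ and sum the identity
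\[
s_jp_j+(1-s_j)(W_j-p_j)=W_j/2-2(s_j-\tfrac12)(W_j/2-p_j).
\]

(2) Let the rules $S_i$ attain $f(q\one)$. By subadditivity,
\[
g_i^p(t_i,A_i)\ge w_i(t_i,S_i\cap A_i)-p(S_i)\ge w_i(t_i,S_i)-w_i(t_i,S_i\setminus A_i)-p(S_i).
\]
The randomized rules $t_i\mapsto S_i\setminus A_i$ satisfy $\sum_i\Pr[j\in S_i\setminus A_i]\le qs_j$. Hence
\[
\Phi(p)\ge f(q\one)-f(qs)+p\cdot(s-q\one).
\]
Let $\gamma\in[0,R]^m$ attain the minimum in~\eqref{eq:fdual} for $x=q^2\one$. Using the same $\gamma$ for $x=qs$ gives $f(qs)\le f(q^2\one)+q\gamma\cdot(s-q\one)$. Take $p^*=q\gamma$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tpt}}

Let $q_l=2^{-2^l}$, so that $q_0=1/2$, $q_{l+1}=q_l^2$ and $q_\ell\le1/(16m)$. For each $l=0,\dots,\ell-1$, run price adjustment with supply $q_l$. In round $k$, simulate $\TPT(z+p^k)$ on fresh samples. Let $d^k$ be the empirical vector of sale probabilities, and let $\widehat\Phi(p^k)$ be the empirical estimate of $\Phi(p^k)$.

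Every price is at most $100mnR$, so $\Phi(p^k)$ is the mean of a variable in $[0,101m^2nR]$. By Lemma~\ref{lem:basic}, each simulation evaluates this variable with polynomially many queries. By Hoeffding's inequality and a union bound over the $\ell K$ rounds, polynomially many simulations per round ensure the following with probability at least $1-\delta$. In every round,
\[
\|d^k-s(p^k)\|_\infty\le\frac{1}{10^4m^2n}\qquad\text{and}\qquad|\widehat\Phi(p^k)-\Phi(p^k)|\le\frac{R}{100}.
\]
We use the same number of simulations in all rounds, so the prices have polynomial bit complexity. Assume that these bounds hold. For $p^*\in[0,R]^m$ we have $\|p^*-p^k\|_1\le100m^2nR$. So Lemma~\ref{lem:adjust}(1) gives, for the run with supply $q_l$,
\begin{equation}\label{eq:regret}
\frac1K\sum_k\big(s(p^k)-q_l\one\big)\cdot(p^*-p^k)\le0.02R .
\end{equation}

Output the visited vector $\hat p$ with the largest estimate, and let $C=(\widehat\Phi(\hat p)-4.51R)/4$. By Lemma~\ref{lem:phirev}, $\rev(\TPT(z+\hat p))\ge C$. Moreover, every visited vector $p$ satisfies
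\begin{equation}\label{eq:visited}
\Phi(p)\le4C+4.52R .
\end{equation}

Suppose first that the valuations are XOS. Average Lemma~\ref{lem:smooth}(1) over the run with supply $1/2$. By~\eqref{eq:regret} and~\eqref{eq:visited}, $W/2\le4C+4.56R$. Theorem~\ref{thm:core} then gives $\opt\le16\,C+22.24R$.

In general, averaging Lemma~\ref{lem:smooth}(2) over the run with supply $q_l$ gives
\[
f(q_l\one)-f(q_{l+1}\one)\le4C+4.54R .
\]
Discarding each allocated set with probability $1/2$ shows that $f(q_0\one)\ge W/2$. Since $w_i(t_i,S)\le R|S|$, we also have $f(q_\ell\one)\le q_\ell mR\le R/16$. Summing over $l$ yields $W/2\le\ell(4C+4.54R)+R/16$. By Theorem~\ref{thm:core},
\[
\opt\le\ell(16\,C+18.16R)+4.25R\le\ell(16\,C+22.5R).
\]
This proves the proposition. \qed

\section{Missing Proof from Section~\ref{sec:samples}}\label{app:samples}

\begin{proof}[Proof of Theorem~\ref{thm:samples}]
Let $\gamma=\varepsilon/(2nm(n+m))$. Draw $O(\gamma^{-2}\log(2nm/\delta))$ samples of each $V_{ij}$, and let $\widehat G_{ij}$ be the empirical version of $G_{ij}$. By the Dvoretzky--Kiefer--Wolfowitz inequality~\cite{DKW56}, with probability at least $1-\delta/2$ we have $|\widehat G_{ij}(r)-G_{ij}(r)|\le\gamma$ for all $i,j,r$. Assume this.

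Run the algorithm of Appendix~\ref{app:rpp} on $\widehat G$. It returns a dual solution $(z,y,\hat\rho)$ for $\widehat G$, of value $\widehat R$. It also returns prices $\mathbf{r}$ in $[0,1]\cup\{\infty\}$ with $\widehat F(\mathbf{r})\ge4\widehat R/27$, where $\widehat F$ is~\eqref{eq:F} with $\widehat G$ in place of $G$.

Put $\rho_{ij}=\hat\rho_{ij}+\gamma$. The left side of~\eqref{eq:dual} is positive only if $0<r-z_j-y_i\le1$, and then replacing $\widehat G$ by $G$ changes it by at most $\gamma$. So $(z,y,\rho)$ is a dual solution for the true distributions, of value $R=\widehat R+nm\gamma$. Each of the $nm$ terms of~\eqref{eq:F} changes by at most $(n+m)\gamma$ under the same replacement. The RPP therefore earns at least
\[
F(\mathbf{r})\ge4\widehat R/27-nm(n+m)\gamma\ge4R/27-\varepsilon .
\]
Now apply Proposition~\ref{prop:sbp} or Proposition~\ref{prop:tpt} to $(z,y,\rho)$, with failure probability $\delta/2$ and fresh samples from the true distributions. Choose between the two mechanisms as in Section~\ref{sec:main}. The revenue is at least $\max\{C,4R/27\}-\varepsilon$, and the upper bounds on $\opt$ are unchanged.
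\end{proof}

\section{A Smaller Constant without the Time Bound}\label{app:exist}

If running time is ignored, the fixed core combines directly with a prophet inequality. We use the following theorem from a recent preprint. No other part of the paper depends on it.

\begin{fact}[{\cite[Theorem~1.1]{KMRS26}}]\label{fact:quarter}
Suppose that bidders with independent, finitely supported, normalized, monotone and subadditive valuations arrive in a known order. For every $\varepsilon>0$, some online allocation algorithm has expected welfare at least $1/4-\varepsilon$ times the value of the ex-ante configuration LP.
\end{fact}

\begin{theorem}\label{thm:exist}
If the valuations are subadditive over independent items, some RPP or SBP earns at least $\opt/167$.
\end{theorem}

\begin{proof}
Take the dual solution of Lemma~\ref{lem:rpp}. Let $\Gamma_{n+1}=0$ and
\[
\Gamma_i(A)=\E\Big[\max_{X\subseteq A}\{w_i(t_i,X)+\Gamma_{i+1}(A\setminus X)\}\Big].
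\]
This is the best core welfare that an online algorithm can obtain from bidders $i,\dots,n$ and items $A$. It is monotone in $A$. The ex-ante configuration LP of the core valuations has value $W$, so Fact~\ref{fact:quarter} gives $\Gamma_1([m])\ge W/4$.

Fix $i$ and $A$. Let $\Delta(X)=\Gamma_{i+1}(A)-\Gamma_{i+1}(A\setminus X)$, which is nonnegative and monotone, and let
\[
g(t)=\max_{X\subseteq A}\{w_i(t,X)-\Delta(X)\},\qquad h(t)=\max_{X\subseteq A}\{w_i(t,X)-\Delta(X)/2\}.
\]
Then $\E[g]=\Gamma_i(A)-\Gamma_{i+1}(A)$. Given $t,t^1,t^2$, split a maximizer $X$ for $g(t)$ into the part $X_1$ where $t$ agrees with $t^1$, the part $X_2$ of the remainder where it agrees with $t^2$, and the rest. Since $\Delta(X)\ge(\Delta(X_1)+\Delta(X_2))/2$, inequality~\eqref{eq:twopoint} holds with $\lambda=\lambda_i$. Let $\theta$ be the least number with $\Pr[h\le\theta]\ge1/2$. Then $\Pr[h\ge\theta]\ge1/2$, and~\eqref{eq:conc} gives $\E[g]\le2\theta+2\lambda_i$.

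When bidder $i$ finds $A$ unsold, price each nonempty $X\subseteq A$ at $\theta+z(X)+\Delta(X)/2$. Suppose that $h(t_i)\ge\theta>0$. Take a maximizer for $h(t_i)$, and then the subset that attains its core value. This subset is nonempty and has nonnegative utility, so she buys. If $X_i$ denotes her purchase, her expected payment is therefore at least
\[
\frac\theta2+\frac12\,\E[\Delta(X_i)]\ \ge\ \frac14\,\E[g]-\frac{\lambda_i}2+\frac14\,\E[\Delta(X_i)]
\ =\ \frac14\Big(\Gamma_i(A)-\E[\Gamma_{i+1}(A\setminus X_i)]\Big)-\frac{\lambda_i}2 .
\]
Summing over $i$ shows that this SBP $\cM$ has $\rev(\cM)\ge W/16-R/2$. By Theorem~\ref{thm:core}, $\opt\le32\,\rev(\cM)+20R$. Lemma~\ref{lem:rpp} completes the proof, since $32+20\cdot27/4=167$.
\end{proof}

\begin{thebibliography}{DKLRS24}
\small

\bibitem[BHK+24]{BHK24} K.~Banihashem, M.~Hajiaghayi, D.~R. Kowalski, P.~Krysta and J.~Olkowski. Power of posted-price mechanisms for prophet inequalities. In \emph{SODA}, 2024.

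\bibitem[CC23]{CC23} J.~Correa and A.~Cristi. A constant factor prophet inequality for online combinatorial auctions. In \emph{STOC}, 2023.

\bibitem[CCW23]{CCW23} Y.~Cai, Z.~Chen and J.~Wu. Simultaneous auctions are approximately revenue-optimal for subadditive bidders. In \emph{FOCS}, 2023. arXiv:2310.07977.

\bibitem[CD17]{CD17} Y.~Cai and C.~Daskalakis. Learning multi-item auctions with (or without) samples. In \emph{FOCS}, 2017.

\bibitem[CD26]{CD26} S.~Chawla and T.~Dang. A constant-factor single-sample prophet inequality for subadditive valuations. arXiv:2611.31685, 2026.

\bibitem[CDW16]{CDW16} Y.~Cai, N.~R. Devanur and S.~M. Weinberg. A duality based unified approach to Bayesian mechanism design. In \emph{STOC}, 2016.

\bibitem[CHK07]{CHK07} S.~Chawla, J.~D. Hartline and R.~Kleinberg. Algorithmic pricing via virtual valuations. In \emph{EC}, 2007.

\bibitem[CHMS10]{CHMS10} S.~Chawla, J.~D. Hartline, D.~L. Malec and B.~Sivan. Multi-parameter mechanism design and sequential posted pricing. In \emph{STOC}, 2010.

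\bibitem[CM16]{CM16} S.~Chawla and J.~B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. In \emph{EC}, 2016.

\bibitem[COZ22]{COZ22} Y.~Cai, A.~Oikonomou and M.~Zhao. Computing simple mechanisms: Lift-and-round over marginal reduced forms. In \emph{STOC}, 2022. arXiv:2111.03962.

\bibitem[CZ17]{CZ17} Y.~Cai and M.~Zhao. Simple mechanisms for subadditive buyers via duality. In \emph{STOC}, 2017.

\bibitem[DKL20]{DKL20} P.~D\"utting, T.~Kesselheim and B.~Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. In \emph{FOCS}, 2020. arXiv:2004.09784.

\bibitem[DKLRS24]{DKLRS24} P.~D\"utting, T.~Kesselheim, B.~Lucier, R.~Reiffenh\"auser and S.~Singla. Online combinatorial allocations and auctions with few samples. In \emph{FOCS}, 2024. arXiv:2409.11091.

\bibitem[DKW56]{DKW56} A.~Dvoretzky, J.~Kiefer and J.~Wolfowitz. Asymptotic minimax character of the sample distribution function and of the classical multinomial estimator. \emph{Ann. Math. Statist.}, 27:642--669, 1956.

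\bibitem[Fei09]{Fei09} U.~Feige. On maximizing welfare when utility functions are subadditive. \emph{SIAM J. Comput.}, 39:122--142, 2009.

\bibitem[FGL15]{FGL15} M.~Feldman, N.~Gravin and B.~Lucier. Combinatorial auctions via posted prices. In \emph{SODA}, 2015.

\bibitem[KMRS26]{KMRS26} T.~Kroll, C.~MacRury, R.~Reiffenh\"auser and S.~M. Sundaram. An efficient $1/4$-competitive prophet inequality for subadditive combinatorial allocations. arXiv:2612.11643, 2026.

\bibitem[LY13]{LY13} X.~Li and A.~C.-C. Yao. On revenue maximization for selling multiple independently distributed items. \emph{Proc. Natl. Acad. Sci. USA}, 110:11232--11237, 2013.

\bibitem[MNP+26]{MNP26} C.~MacRury, R.~Neogi, K.~Pashkovich, S.~Singla, S.~M. Sundaram and C.~Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050, 2026. To appear in \emph{SODA} 2027.

\bibitem[Mye81]{Mye81} R.~B. Myerson. Optimal auction design. \emph{Math. Oper. Res.}, 6:58--73, 1981.

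\bibitem[RS26]{RS26} A.~Rubinstein and S.~Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.

\bibitem[RW15]{RW15} A.~Rubinstein and S.~M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. In \emph{EC}, 2015.

\bibitem[RZ83]{RZ83} J.~Riley and R.~Zeckhauser. Optimal selling strategies: When to haggle, when to hold firm. \emph{Quart. J. Econ.}, 98:267--289, 1983.

\bibitem[Sch03]{Sch03} G.~Schechtman. Concentration, results and applications. In \emph{Handbook of the Geometry of Banach Spaces}, volume~2. Elsevier, 2003.

\bibitem[Tal95]{Tal95} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES}, 81:73--205, 1995.

\bibitem[Zin03]{Zin03} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.

\end{thebibliography}

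\end{document}
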